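\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\SB}{\mathrm{SB}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}

\title{An Adian--Rabin Theorem for Smooth Projective Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

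\begin{abstract}
We show that no Markov property of the fundamental group of a smooth projective
complex surface can be recognized by an algorithm. We also embed every finitely
presented group in the fundamental group of a smooth projective surface without
nontrivial finite \'etale covers. The proof uses line arrangements on ball
quotients and twisted Prym representations of Lefschetz pencils.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper proves the analogue of the Adian--Rabin theorem for fundamental
groups of smooth projective varieties. We call such groups \emph{projective}.
Varieties are connected, $\Qbar$ is the algebraic closure of $\Q$ in $\C$, and
$\pi_1$ is the topological fundamental group.

An isomorphism-invariant property $\mathcal P$ of projective groups is a
\emph{Markov property} if some projective group has $\mathcal P$, and some
finitely presented group embeds in no projective group having $\mathcal P$.

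\begin{thm}\label{thm:main}
Let $\mathcal P$ be a Markov property of projective groups. There is no
algorithm which, given equations of a smooth projective surface $X$ over
$\Qbar$, decides whether $\pi_1(X)$ has $\mathcal P$. If the trivial group has
$\mathcal P$, this remains true when the input is promised to have trivial
\'etale fundamental group.
\end{thm}

\begin{cor}\label{cor:list}
None of the following properties of $\pi_1(X)$ is decidable: being trivial,
finite, solvable, amenable, torsion-free, hyperbolic, $\mathrm{CAT}(0)$,
linear, residually finite or simple; having finite cohomological dimension;
having solvable word problem.
\end{cor}

The same construction gives an embedding theorem.

\begin{thm}\label{thm:embed}
Every finitely presented group embeds in $\pi_1(X)$ for some smooth projective
surface $X$ over $\Qbar$ with trivial \'etale fundamental group.
\end{thm}

\subsection{Comparison with previous results}
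Adian \cite{Adian} and Rabin \cite{Rabin} proved that Markov properties of
finitely presented groups are undecidable. Their theorem passes to any class of
spaces in which all finite presentations can be effectively realized. Examples
are symplectic $4$-manifolds \cite{Gompf} and singular projective varieties
\cite{Simpson,KK}. This route is closed for smooth projective varieties: Hodge
theory restricts their fundamental groups, and the class is not closed under
the free products and amalgams used by Adian and Rabin.

Toledo \cite{Toledo} found the first projective groups that are not residually
finite. The closest earlier result to Theorem~\ref{thm:embed} is the following
recent one.

\begin{thm}[Hu--Wu \cite{HW}]
There are smooth projective complex surfaces with infinite fundamental group
and trivial \'etale fundamental group.
\end{thm}

Theorem~\ref{thm:embed} shows that the fundamental group of such a surface can
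contain any prescribed finitely presented group. It is the projective version
of the fact that finitely presented groups embed in finitely presented groups
without nontrivial finite quotients; see \cite{Bridson}. Our proof does not use
\cite{HW}.

\subsection{Strategy of proof}
A line bundle $N$ on a surface $S$ defines a central extension $\Pi(S,N)$ of
$\pi_1(S)$ by a group $\langle z\rangle$ of order at most two
(Section~\ref{sec:Pi}). This group links the two halves of the argument.

\subsubsection{Arrangements on a ball quotient}
We encode Slofstra's solution groups \cite{Slofstra} by chains of complex lines
near the boundary of the ball, and then pass to a compact quotient.

\begin{thm}[=Theorem~\ref{thm:ball-proof}]\label{thm:ball}
Let $G$ be finitely presented and let $J\in G$ be central with $J^2=1$. There
are a smooth projective surface $S$ and a line bundle $N$, both over $\Qbar$,
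and an embedding $G\hookrightarrow\Pi(S,N)$ sending $J$ to $z$.
\end{thm}

\subsubsection{A Lefschetz pencil}
The group $\pi_1(S)$ above is infinite even if $G$ is trivial. We therefore
replace it by a group that collapses completely when $z=1$.

\begin{thm}[=Theorem~\ref{thm:pencil-proof}]\label{thm:pencil}
From $(S,N)$ over $\Qbar$ one can compute a finitely presented group $\Gamma$
with the following properties, where $\Pi=\Pi(S,N)$.
\begin{enumerate}[label=(\roman*)]
\item If $z=1$ in $\Pi$, then $\Gamma$ is trivial.
\item If $z$ dies in every finite quotient of $\Pi$, then $\Gamma$ has no
nontrivial finite quotient.
\item If $z\neq1$, then $\Gamma$ has a projective quotient containing a copy of
every subgroup $A\subset\Pi$ with $H_1(A,\Z)=H_2(A,\Z)=0$.
\end{enumerate}
\end{thm}

Here $\Gamma$ is a quotient of the fundamental group of the space of reduced
divisors of $N$ on the members of a pencil. The idea of producing projective
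groups by killing powers of Dehn twists appears in \cite{BK,EF}, and our
relations are modelled on Assion's braid presentation of symplectic groups over
$\F_3$ \cite{Assion}.

\subsection{Disclosure of AI use}
This paper, including its proofs, was produced by an AI system.

\section{Notations and preliminaries}

\subsection{The group of a line bundle}\label{sec:Pi}
Let $N$ be a complex line bundle on a connected space $Y$, and let $N^\times$
be the complement of the zero section. The loop $z$ around the origin of a
fiber is central in $\pi_1(N^\times)$. Put
\[
\Pi(Y,N):=\pi_1(N^\times)/\langle z^2\rangle .
\]
For any line bundle $L$ we have $\Pi(Y,N\otimes L^2)\simeq\Pi(Y,N)$, compatibly
with $z$. Indeed, both are the quotient of $\pi_1(N^\times\times_YL^\times)$ by
$z_N^2$ and $z_L$.

\subsection{Orbifold fillings}
The next lemma is a standard use of the Lefschetz theorem; compare
\cite{Simpson}. Homotopy groups of a stack are those of its classifying space.

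\begin{lemma}\label{lem:stack}
Let $\cM$ be a root stack over a smooth projective variety along a simple
normal crossing divisor. There are a smooth projective surface $S$ and a
morphism $S\to\cM$ inducing isomorphisms $\pi_1(S)\simeq\pi_1(\cM)$ and
$\Pi(S,N)\simeq\Pi(\cM,N)$ for every line bundle $N$ on $\cM$.
\end{lemma}

\begin{proof}
Let $F$ be the sum of $\cO$ and the tautological roots. In
$\mathcal Y=\PP(F^{\oplus3})$ the points with nontrivial stabilizer have
codimension at least three, and the coarse space of $\mathcal Y$ is projective.
A general linear section $S$ of dimension two therefore lies in the smooth open
variety $Y^\circ\subset\mathcal Y$ where the stabilizers are trivial. Each of
the maps $S\to Y^\circ\to\mathcal Y\to\cM$ is bijective on $\pi_1$ and
surjective on $\pi_2$. For the first this is the quasi-projective Lefschetz
theorem \cite[Part~II, \S5.1]{GM}. The last assertion follows from the homotopy
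sequence of $N^\times$.
\end{proof}

By spreading out and Ehresmann's theorem, a smooth projective variety with a
line bundle can be replaced by one over $\Qbar$ with the same topology.

Let $U$ be smooth and quasi-projective. An element of $\pi_1(U)$ is
\emph{peripheral} if it is conjugate to a power of the image of a small loop
around a puncture of an algebraic curve mapping to $U$.

\begin{lemma}\label{lem:fill}
Let $\rho$ be a homomorphism on $\pi_1(U)$ sending every peripheral element to
an element of finite order, and let $r_1,\dots,r_k\in\ker\rho$ be peripheral.
Then $\rho$ factors through a projective quotient of $\pi_1(U)$ in which all
$r_i$ are trivial.
\end{lemma}

\begin{proof}
Take a projective compactification with simple normal crossing boundary. After
blowing up strata, each of the $k$ curve germs meets at most one boundary
component, so each $r_i$ is a power of a meridian. Give each boundary component
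the order of the image of its meridian under $\rho$, and apply
Lemma~\ref{lem:stack} to the resulting root stack.
\end{proof}

\subsection{Solution groups}
The \emph{solution group} of a linear system over $\F_2$ has a generator for
each variable and a central generator $J$, all of square one. The variables in
each equation commute, and their product is $J^b$, where $b$ is the right-hand
side.

\begin{thm}[{Slofstra \cite[Theorem~3.1, proofs of Corollaries~3.2 and~3.3]{Slofstra}}]
\label{thm:slofstra}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item A finitely presented group with a central element of square one embeds in
a solution group, with that element sent to $J$.
\item There is a finitely presented group with a central element of order two
that dies in every finite quotient.
\item It is undecidable whether $J=1$ in a given solution group.
\end{enumerate}
\end{thm}

Every solution group has a presentation in which $J$ is central, all generators
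have square one, and each remaining relation has the form
\begin{equation}\label{eq:triangle}
xx'x''=J^b,
\end{equation}
with repeated letters allowed. To see this, add a generator $e$ with $eee=1$ to
pad short equations, and generators for partial products to split long ones.
Express the commutation of $x$ and $x'$ by a new generator $y$ with $xx'y=1$.

\subsection{The Burau representation at $-1$}
Let $\Delta$ be a disc with an odd number of marked points, and let
$\widetilde\Delta$ be its double cover branched at these points. The braid
group of $\Delta$ acts on the unimodular symplectic lattice
$H_1(\widetilde\Delta,\Z)$; this is the \emph{Burau representation}. Put
$\tau_u(x)=x+\langle x,u\rangle u$. A half twist acts as $\tau_u$, where $u$ is
the class of the circle above its arc. The Dehn twist about a curve enclosing
an even number of points acts as $\tau_u^2$, where $u$ is the class of either
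lift of the curve.

\begin{thm}[{Brendle--Margalit--Putman \cite[Theorem~C and the paragraph following it]{BMP}}]
\label{thm:BMP}
The kernel of the Burau representation is generated by the squares of Dehn
twists about curves enclosing three or five points.
\end{thm}

For orthogonal $u,v$, put $e(u,v)x=x+\langle x,u\rangle v+\langle x,v\rangle u$.
Then
\[
\tau_{u+v}=\tau_u\tau_v\,e(u,v),\qquad e(u,-v)=e(u,v)^{-1},\qquad
e(u,u)=\tau_u^2 .
\]
If $u,u'$ are orthogonal to each other and to $v,v'$, direct multiplication gives
\begin{equation}\label{eq:comm}
[e(u,v)^a,\,e(u',v')^b]=e(u,u')^{ab\langle v',v\rangle}.
\end{equation}

\section{Line arrangements in the ball}

Let $\BB\subset\C^2$ be the open unit ball. By an \emph{arrangement} we mean a
finite set $\cA$ of complex lines meeting $\BB$, with a label $b_P\in\{0,1\}$
at each multiple point $P\in\BB$. We require that no two lines meet on
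$\partial\BB$, that all multiple points in $\BB$ are double or triple, and that
each line contains at most one of these triple points.

Let $h_P$ be a small loop around $P$ in a general complex line through $P$. The
local fundamental group at $P$ is generated by meridians of the lines through
$P$ whose product is $h_P$. Define
\[
G(\cA):=\bigl(\pi_1(\BB\setminus\cA)\times\langle J\mid J^2\rangle\bigr)
\big/\langle\!\langle\,\text{squares of meridians},\ h_PJ^{b_P}\,\rangle\!\rangle .
\]
Every local group has elementary abelian image in $G(\cA)$: if
$a^2=b^2=c^2=1$ and $abc\in\langle J\rangle$, then $(ab)^2=1$.

\begin{prop}\label{prop:arr}
Every solution group $G$ embeds in some $G(\cA)$, with $J\mapsto J$.
\end{prop}

\begin{proof}
Present $G$ as in \eqref{eq:triangle}. Choose a finite graph with all degrees
at most three, and with one trivalent \emph{relation vertex} for each relation.
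We require that the components of the complement of the relation vertices
correspond to the generators other than $J$, and that the branches at a
relation vertex correspond to its three letters.

Embed the graph in $\partial\BB$ so that near each trivalent vertex it is, in
suitable unitary coordinates, the star
\[
(\cos s,\ \omega^k\sin s),\qquad s\geq0,\quad k=0,1,2,\quad\omega=e^{2\pi i/3}.
\]
These arcs are Legendrian. By Legendrian approximation \cite[\S3.3]{Geiges} we
can make all edges smooth and Legendrian.

\smallskip\noindent\emph{The lines.}
Let $r>0$ be small and put $c=\sqrt{1-r^2}$. Choose points along the graph,
with consecutive points at arclength between $1.4r$ and $1.6r$. We include
every vertex except the relation vertices. At a relation vertex we start each
branch at $s=r/2$. Each chosen point $p$ has a generator $x_p$ attached to it.
Put
\[
L_p=\{y:\langle y,p\rangle=c\},\qquad
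W_p=\{y\in\BB:\langle y,p\rangle\in[c,1)\}.
\]
The lines $L_p\neq L_q$ meet in $\BB$ exactly when $(p,c)$ and $(q,c)$ span a
positive plane in $\C^{2,1}$, that is, when $|\langle p,q\rangle-c^2|<r^2$.
There are three cases.
\begin{itemize}
\item If $p,q$ are consecutive at arclength $d$, the Legendrian condition gives
$\langle p,q\rangle=1-d^2/2+O(d^3)$. So the lines meet in $\BB$. We label this
point by $0$.
\item The three first lines at a relation vertex pass through
$(c/\cos(r/2),0)\in\BB$. We label this point by the exponent $b$ of the
relation.
\item For all other $p\neq q$ we have $|p-q|>2r$ when $r$ is small. The closest
case is $s=r/2$, $s'=1.9r$ on two branches of a star, where
$s^2+ss'+s'^2=4.81r^2$. Hence $|p+q|<2c$. It follows that $W_p\cap W_q$ is
empty and that $L_p,L_q$ do not meet in $\overline\BB$.
\end{itemize}
Thus $\cA=\{L_p\}$ is an arrangement.

\smallskip\noindent\emph{The map $G(\cA)\to G$.}
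The $W_p$ are closed real hypersurfaces in $\BB\setminus\cA$, and two of them
meet only if their generators commute. Send a general loop to the ordered
product of the $x_p$ over its crossings with the $W_p$. This is homotopy
invariant. It sends meridians to elements of square one and $h_P$ to $J^{b_P}$,
so it defines a homomorphism $G(\cA)\to G$.

\smallskip\noindent\emph{A section.}
The set $\BB'=\BB\setminus\bigcup W_p$ is star-shaped about $0$. A point of
$L_p\cap\BB$ lying on no other $W_q$ therefore determines a meridian, based
through $\BB'$, and this meridian is locally constant. The other $W_q$ meet the
disc $L_p\cap\BB$ in segments from the multiple points to the boundary.
Segments from different multiple points are disjoint, and a line through a
triple point has only one other multiple point. So some component of the
complement of the segments has all multiple points of $L_p$ in its closure. Let
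$g_p\in G(\cA)$ be its meridian.

Near a multiple point $P$ the set $\BB'$ is connected, so the $g_p$ with
$P\in L_p$ are meridians in one and the same local group. Its image is abelian,
so their product is $J^{b_P}$. The double points show that $g_p$ depends only
on $x_p$, and the triple points give \eqref{eq:triangle}. Hence
$x_p\mapsto g_p$ defines a section of $G(\cA)\to G$.
\end{proof}

\section{Passage to a compact ball quotient}

\begin{thm}\label{thm:ball-proof}
Let $G$ be finitely presented and let $J\in G$ be central with $J^2=1$. There
are a smooth projective surface $S$ and a line bundle $N$, both over $\Qbar$,
and an embedding $G\hookrightarrow\Pi(S,N)$ sending $J$ to $z$.
\end{thm}

By Theorem~\ref{thm:slofstra}(i) and Proposition~\ref{prop:arr}, we may assume
$G=G(\cA)$ with $\cA=\{L_1,\dots,L_m\}$. From now on $L_i$ denotes the part of
the line inside $\BB$. Rescale $\BB$ to be the ball of the Hermitian form
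\[
|y_1|^2+|y_2|^2-\sqrt2\,|y_0|^2
\]
over $k=\Q(\sqrt2,i)$. A small perturbation preserving the triple points does
not change the topology of $(\BB,\cA)$, so we may assume that the lines are
defined over $k$. Fix a concentric ball $\BB_0\Subset\BB$ containing the
multiple points, with $\pi_1(\BB_0\setminus\cA)=\pi_1(\BB\setminus\cA)$.

Let $\pr_i:\BB\to L_i$ be the orthogonal projection for the Bergman metric. In
coordinates where $L_i=\{y_2=0\}$ it is $y\mapsto y_1$. For a large disc
$E_i\Subset L_i$, the complement of $\Omega_i=\pr_i^{-1}(E_i)$ lies in a small
neighborhood of the circle $\partial L_i$. These circles are disjoint, so we
can arrange
\begin{equation}\label{eq:omega}
\BB_0\cup L_j\cup(\BB\setminus\Omega_j)\subset\Omega_i\qquad(j\neq i).
\end{equation}

Let $\Lambda$ be a torsion-free principal congruence subgroup of the special
unitary group of the form over $\cO_k$. It is a cocompact lattice, so
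$M=\Lambda\backslash\BB$ is a smooth projective surface. Let $\Lambda_i$ be the
stabilizer of $L_i$. Write $L_i=v_i^\perp$ with $v_i$ integral. Since the
conjugate form is definite, only finitely many integral vectors of a given
positive norm have a line meeting a given compact set. Hence
$\widetilde D=\Lambda\cA$ is locally finite and covers a divisor $D\subset M$.
As $\lambda v_i$ is congruent to $v_i$ modulo the level, a sufficiently deep
level also ensures:
\begin{enumerate}[label=(\alph*)]
\item if $\lambda\in\Lambda$ and $\lambda L_i$ meets $\BB_0$, then
$\lambda\in\Lambda_i$;
\item the discs $\lambda\overline{E_i}$, $\lambda\in\Lambda_i$, are pairwise
disjoint.
\end{enumerate}

A \emph{reduced word} is a product $\lambda_1\cdots\lambda_l$ with
$1\neq\lambda_a\in\Lambda_{i_a}$ and $i_a\neq i_{a+1}$. We call the $G$-torsor
on $\BB\setminus\cA$ given by $\pi_1(\BB\setminus\cA)\to G$ \emph{standard}.

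\begin{lemma}\label{lem:tree}
Let $F$ be a finite nonempty set of reduced words, closed under taking initial
segments. The multiple points of $F\cA$ are the $F$-translates of those of
$\cA$. There is a $G$-torsor on $\BB\setminus F\cA$ which, for each $\nu\in F$,
restricts on $\nu(\BB_0\setminus\cA)$ to the translate of the standard torsor.
\end{lemma}

\begin{proof}
By (b) and \eqref{eq:omega}, $\lambda\Omega_i\subset\Omega_j$ for
$1\neq\lambda\in\Lambda_i$ and $j\neq i$. So a nonempty reduced word
$\lambda_1\cdots\lambda_l$ maps $\BB_0$, and every $L_j$ with $j\neq i_l$, into
$\lambda_1\Omega_{i_1}$.

We add words to $F$ one at a time. Let $\mu$ be the new word, with last letter
in $\Lambda_i$, and translate by $\mu^{-1}$. The new copy of the arrangement
becomes $\cA$. Each old word $\nu$ becomes $\mu^{-1}\nu$, whose reduced form
begins with a letter of $\Lambda_i$. Hence $L_i$ is an old line, while all
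other old lines and all old copies of $\BB_0$ lie in finitely many sets
$\lambda\Omega_i$ with $1\neq\lambda\in\Lambda_i$. The new lines and $\BB_0$
lie in $\Omega_i$.

Choose a properly embedded arc $a\subset L_i$ separating $\overline{E_i}$ from
these finitely many discs $\lambda\overline{E_i}$. The wall $\pr_i^{-1}(a)$
meets no line except $L_i$, and $\pr_i^{-1}(a)\setminus L_i$ retracts onto a
meridian of $L_i$. The old torsor and the standard torsor have conjugate
monodromy along this meridian. So we can glue the old torsor on one side of the
wall to the standard torsor on the other.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ball-proof}]
By (a), the multiple points $P$ of $\cA$ have distinct images in $M$, and no
further branch of $D$ passes through them. Blow them up, with exceptional
curves $F_P$, and resolve the other singularities of $D$. Let $\cM$ be the root
stack with order one along the $F_P$ and order two along every other boundary
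component. Put $N=\cO(\sum b_PF_P)$. Trivializing $N$ away from the boundary,
we see that $\Pi(\cM,N)$ is the quotient of
$\pi_1(M\setminus D)\times\langle z\mid z^2\rangle$ by the elements
$h_Pz^{b_P}$ and the squares of the other boundary meridians. So
$\BB_0\setminus\cA\to M\setminus D$ induces $G\to\Pi(\cM,N)$ with $J\mapsto z$.
By Lemma~\ref{lem:stack}, it suffices to show that this map is injective.

Suppose that $g\in G$ is in the kernel. All relators lie in the normal subgroup
$\pi_1(\BB\setminus\widetilde D)\times\langle z\rangle$. So a representative of
$g$ is a product of lifted relators already over $K\setminus\widetilde D$, for
some ball $\BB_0\subset K\Subset\BB$.

Let $\Lambda'\subset\Lambda$ be generated by the $\Lambda_i$. By (a),
translates of $\cA$ by elements of different left cosets of $\Lambda'$ have no
line in common. Choose representatives $\mu_1=1,\mu_2,\dots,\mu_d$ of distinct
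cosets, and a set $F$ as in Lemma~\ref{lem:tree}, so that the sets $\mu_aF\cA$
account for all lines of $\widetilde D$ meeting $K$ and all translates of the
points $P$ in $K$. Lemma~\ref{lem:tree} gives $d$ torsors, hence a homomorphism
\[
\psi:\pi_1(K\setminus\widetilde D)\times\langle z\rangle\longrightarrow
\widehat G,\qquad z\mapsto J .
\]
Here $\widehat G$ is the quotient of $G^d$ identifying the $d$ copies of $J$.

Every local group has elementary abelian image in each factor, so $\psi$ kills
the squares of all boundary meridians. A translate of $h_P$ has monodromy
$J^{b_P}$ in one factor and, by (a), trivial monodromy in the others. Thus
$\psi$ kills the lifted relators. On $\BB_0\setminus\cA$ the first torsor is
standard and the others are trivial. Since the first factor embeds in
$\widehat G$, we get $g=1$.
\end{proof}

\section{The group of a Lefschetz pencil}\label{sec:pencil}

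Fix a smooth projective surface $S$ and a line bundle $N$, and put
$\Pi=\Pi(S,N)$. Choose a Lefschetz pencil $(C_t)$ whose members are irreducible
of arithmetic genus $g\geq2$. Twisting $N$ by a square, we may assume that $N$
is very ample and that $n=N\cdot C_t\geq2g+20$. Let $B\subset\PP^1$ be the set
of regular values, and put
\[
U=\{(t,Z):t\in B,\ Z\in|N_{C_t}|\text{ reduced}\}.
\]
This is an open subset of a projective bundle over $B$. Fix a general point
$(C,Z)$ of $U$ and a section $s$ of $N_C$ with divisor $Z$. Let $U_0$ be the
fiber of $U\to B$ through this point.

\subsection{The fiber group}
The surface braid group $B_n(C)$ is a normal subgroup of the mapping class
group $\Mod(C,Z)$. Let $\SB$ be the kernel of the map $B_n(C)\to H_1(C,\Z)$
that sends a braid to the class of its strands.

\begin{lemma}\label{lem:SB}
The natural map $\pi_1(U_0)\to B_n(C)$ is an isomorphism onto $\SB$.
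\end{lemma}

\begin{proof}
For a general line bundle $L$ of degree $n$ on $C$ in place of $N_C$, this is
the theorem of Dolgachev--Libgober and Shimada \cite{DL,Shimada}. Now let $L$
be arbitrary of degree $n$. By Zariski's theorem we may replace $|L|$ by a
general plane $P\subset|L|$. Divisors of degree at most six impose independent
conditions on $|L|$. Hence $P$ meets the discriminant in a curve with only
nodes and cusps, whose numbers depend only on $n$ and $g$ by Pl\"ucker's
formulas. The pairs $(L,P)$ with this property form a connected family, over
which the complements of these curves are topologically locally trivial. So the
assertion passes from general $L$ to all $L$.
\end{proof}

In particular, $\SB$ is generated by half twists, namely the meridians of the
discriminant. By \cite[Lemma~1.5]{Nori}, we have an exact sequence
\begin{equation}\label{eq:exact}
1\longrightarrow\SB\longrightarrow\pi_1(U)\longrightarrow\pi_1(B)
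\longrightarrow1 .
\end{equation}
Injectivity on the left follows from the monodromy map
$\pi_1(U)\to\Mod(C,Z)$, through which $\pi_1(U)$ also acts on $\SB$.

We shall use the following remark. Two systems of disjoint discs in $C$, with
matching numbers of points of $Z$ and missing at least one point of $Z$, differ
by an element of $\SB$. Indeed, they differ by a braid, and we can correct its
homology class by pushing a point in the complement of the discs.

\subsection{The singular fibers}\label{sec:local}
Let $t=0$ be a critical value. Choose sections $s_0,s_1$ of $N$ on $S$, with
$s_0$ general among those vanishing at the node of $C_0$ and with $s_1$ nonzero
there. By the Morse splitting lemma there are local coordinates $(\xi,\eta)$ in
which $t=\eta^2-\xi^2$ and the level curves of $s_0/s_1$ are the lines $\xi=a$.
The corresponding sections give a map to $U$ from
\[
U_{\mathrm{loc}}=\{(t,a)\text{ small}:\ t(t+a^2)\neq0\}.
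\]
Its monodromy is supported in the Milnor annulus $W$, which contains the two
points $\xi=a$, $\eta^2=t+a^2$ of the divisor.

Let $b$ and $b'$ be small loops around $t=0$, with $a\neq0$ and $a=0$
respectively. We base both in $U_{\mathrm{loc}}$ at a point with
$|t|\ll|a|^2$, and $b$ acts as the Dehn twist about the vanishing cycle
$v\subset W$. The loop $\kappa=b^4b'^{-4}$ has winding number zero around
$t=0$, so it is a product of meridians of $t+a^2=0$ and their inverses.
Therefore
\begin{equation}\label{eq:kappa}
\kappa\in\SB\text{ is a product of half twists supported in }W
\text{ and their inverses}.
\end{equation}

Transport these data to $(C,Z)$ along paths in $U$ lifting a distinguished
system of paths in $B$. We obtain $W_j,v_j,b_j,b_j',\kappa_j$ for each critical
value. The $v_j$ are nonseparating, and the $b_j$ generate $\pi_1(U)$ together
with $\SB$.

Put $\Pi_C=\Pi(C,N_C)$. Since $C$ is aspherical, $z\neq1$ in $\Pi_C$. For a
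path $\gamma$ in $C\setminus Z$, let $[\gamma]$ be the homotopy class of
$s\circ\gamma$ in $N_C^\times$, modulo $z^2$.

\begin{lemma}\label{lem:vanishing}
The group $\Pi$ is the quotient of $\Pi_C$ by the normal closure of the $[v_j]$.
\end{lemma}

\begin{proof}
Blow up the base points of the pencil; this does not change $\Pi$. Removing a
smooth fiber does not change it either, because its meridian bounds a disc in
an exceptional curve, over which $N$ is trivial. What remains has the homotopy
type of $C$ with thimbles attached along the $v_j$. The cycle $v_j$ stays
disjoint from the moving divisor while it shrinks to the node. So the moving
section lifts the thimble to a disc in $N^\times$ bounded by $s\circ v_j$.
\end{proof}

\subsection{Definition of $\Gamma$}
Let $\sigma$ be a half twist, and let $T_m$ be the Dehn twist about the
boundary of a disc containing $m$ points of $Z$. Define
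\begin{equation}\label{eq:Gamma}
\Gamma:=\pi_1(U)\big/\langle\!\langle\,
\sigma^3,\ T_4^3,\ T_3^2,\ T_5^2,\ b_j^3,\ b_j'^{\,4}\,\rangle\!\rangle .
\end{equation}
All these relators are peripheral. This is clear for $b_j$ and $b_j'$. For the
others, take a general line in $|N_C|$ through a divisor with one point of
multiplicity $m$ and all other points simple. The loop around this divisor is a
half twist if $m=2$, and in general its $m$th power is $T_m$.

If $(S,N)$ is defined over $\Qbar$, all choices can be made effectively over
$\Qbar$. Then $U$ and the loops in \eqref{eq:Gamma} are explicit semialgebraic
sets and paths. Semialgebraic triangulation \cite{BPR} computes a finite
presentation of $\Gamma$.

\section{Twists along bridges}

Let $Q$ be the quotient of $\Mod(C,Z)$ by the subgroup generated by all
elements of the forms $\sigma^3,T_4^3,T_3^2,T_5^2$. This subgroup lies in $\SB$
and dies in $\Gamma$, by the remark after \eqref{eq:exact}. So an identity
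between elements of $\SB$ that holds in $Q$ also holds in $\Gamma$. By
Theorem~\ref{thm:BMP}, two braids in a disc with an odd number of points are
equal in $Q$ whenever they have the same Burau image.

A \emph{pair} is a closed disc containing exactly two points of $Z$, with a
base point on its boundary. Fix disjoint pairs $D_1,D_2$, and let $Z'$ be the
set of remaining points. A \emph{bridge} is an embedded arc $\gamma$ between
the base points which otherwise avoids $D_1\cup D_2\cup Z'$. Let $T_\gamma$ be
the twist about the boundary of a thin neighborhood of
$D_1\cup\gamma\cup D_2$, and put
\[
y(\gamma)=T_\gamma\,T_{\partial D_1}^{-1}\,T_{\partial D_2}^{-1}.
\]
The three factors commute, and $y(\gamma)^3=1$ in $Q$.

Suppose that $D_1\cup\gamma\cup D_2$ lies in a disc with an odd number of
points. Let $\alpha,\beta$ be the lifts of $\partial D_1,\partial D_2$ through
the two ends of a lift of $\gamma$. The Burau image of $T_\gamma$ is
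$\tau_{\alpha+\beta}^2$, and the deck involution acts by $-1$. So for any
bridge $\gamma'$ in this disc,
\begin{equation}\label{eq:burau-y}
y(\gamma')\longmapsto
\begin{cases}
e(\alpha,\beta)^{2}&\text{if }[\gamma']=[\gamma],\\
e(\alpha,\beta)^{-2}&\text{if }[\gamma']=z[\gamma].
\end{cases}
\end{equation}

Let $B'\subset\Mod(C,Z)$ be the braid group of $Z'$ in
$C\setminus(D_1\cup D_2)$. Counting crossings of the strands with $\gamma$
gives a homomorphism $\nu_\gamma:B'\to\Z/2$, which vanishes on half twists. We
have
\begin{equation}\label{eq:parity}
[h\gamma]=z^{\nu_\gamma(h)}[\gamma]\qquad(h\in B').
\end{equation}

\begin{lemma}\label{lem:even}
If $h\in B'$ and $\nu_\gamma(h)=0$, then $h$ commutes with $y(\gamma)$ in $Q$.
\end{lemma}

\begin{proof}
Choose discs $\Delta\subset\Delta'$ containing $D_1\cup\gamma\cup D_2$, with
five and seven points. Put $\gamma_0=\gamma$, and obtain
$\gamma_1\subset\Delta$ by sliding $\gamma$ across the fifth point. We claim
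that for all $h\in B'$,
\[
h\,y(\gamma_\epsilon)\,h^{-1}=y(\gamma_{\epsilon+\nu_\gamma(h)})
\quad\text{in }Q,\qquad\epsilon\in\Z/2 .
\]
For $h$ supported in $\Delta'$ this follows from \eqref{eq:burau-y} and
\eqref{eq:parity}. For $h$ supported outside $\Delta$ it is clear.

These two kinds of braids generate $B'$. Indeed, by van Kampen's theorem they
generate the point-pushing group of a point in $\Delta'\setminus\Delta$. They
also realize every permutation of $Z'$. So they generate the point-pushing
groups of all the points, and these generate the pure braid group.
\end{proof}

\begin{lemma}\label{lem:commute}
For any two bridges $\gamma,\delta$, the elements $y(\gamma)$ and $y(\delta)$
commute in $Q$.
\end{lemma}

\begin{proof}
Take a disc containing $D_1\cup\delta\cup D_2$ and three further points, and
let $\alpha,\beta$ be the classes attached to $\delta$. Among the three points
choose two overlapping pairs, whose classes $p,q$ satisfy
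$\langle p,q\rangle=\pm1$. Join $D_1$ to the first by a bridge $\delta_1$
avoiding $D_2$, and $D_2$ to the second by a bridge $\delta_2$ avoiding $D_1$.
Both $y(\delta_1)$ and $y(\delta_2)$ lie in $B'$, since they become trivial when
$Z'$ is forgotten. Their Burau images are $e(\alpha,p)^{\pm2}$ and
$e(\beta,q)^{\pm2}$. By \eqref{eq:comm},
\[
[y(\delta_1),y(\delta_2)]=y(\delta)^{\pm2}=y(\delta)^{\mp1}\quad\text{in }Q .
\]
Since $\nu_\gamma$ vanishes on commutators, Lemma~\ref{lem:even} applies.
\end{proof}

\begin{lemma}\label{lem:class}
The image of $y(\gamma)$ in $Q$ depends only on $[\gamma]$.
\end{lemma}

\begin{proof}
Suppose $[\gamma]=[\gamma']$. Forget $Z'$ for a moment. There is a framed pure
braid $f$ of the two discs in $C$ with $f\gamma=\gamma'$. Composing with a push
of a disc around $D_1\cup\gamma\cup D_2$, we may assume that the track of $D_1$
is trivial in $\pi_1(C)$. The track of $D_2$ is then trivial too, because
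$\gamma$ and $\gamma'$ are homotopic in $C$. The framed braids with trivial
tracks are normally generated by the two framing twists and the meridian of the
diagonal of $C\times C$. So they are generated by $T_{\partial D_1}$,
$T_{\partial D_2}$ and the twists $T_\delta$ along bridges.

Restoring $Z'$, we get $\gamma'=hf\gamma$ up to isotopy, where $h\in B'$ and
$f$ is a product of such twists and their inverses. By
Lemma~\ref{lem:commute}, $y(f\gamma)=y(\gamma)$ in $Q$. Each twisting curve
bounds a disc with an even number of points, so $[f\gamma]=[\gamma]$. Now
\eqref{eq:parity} gives $\nu_{f\gamma}(h)=0$, and Lemma~\ref{lem:even} gives
$y(\gamma')=y(f\gamma)$.
\end{proof}

\begin{prop}\label{prop:K}
Every class of paths between the base points is represented by a bridge. For
every quotient $\Gamma'$ of $\Gamma$ there is a normal subgroup $K\subset\Pi$
such that $y(\gamma)=y(\gamma')$ in $\Gamma'$ if and only if the image of
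$[\gamma]^{-1}[\gamma']$ lies in $K$. If $z\in K$, then $\Gamma'$ is trivial.
\end{prop}

\begin{proof}
Pushing $D_2$ along a loop $\ell$ in $C\setminus(Z'\cup D_1)$ multiplies the
class of every bridge on the right by $[\ell]$, because
$[\partial D_2]=z^2=1$. Every element of $\Pi_C$ is some $[\ell]$, which proves
the first assertion. Compose this push with the push of a third pair along a
loop of opposite homology class. By \eqref{eq:parity} the effect on classes is
unchanged, and the composite lies in $\SB$. The same applies to $D_1$ and left
multiplication.

By Lemma~\ref{lem:class}, equality of $y(\gamma)$ and $y(\gamma')$ in $\Gamma'$
is an equivalence relation on classes. It is preserved by conjugation by $\SB$,
hence by left and right multiplication. It is therefore congruence modulo a
normal subgroup $K_C\subset\Pi_C$.

We show that $[v_j]\in K_C$. Changing the $j$th path by an element of $\SB$
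changes neither $\Gamma$ nor the conjugacy class of $[v_j]$. So we may assume
that $W_j$ is disjoint from $D_1\cup D_2$. In $\Gamma$ we have
\begin{equation}\label{eq:bkappa}
b_j=b_j^4b_j'^{-4}=\kappa_j .
\end{equation}
By \eqref{eq:kappa} and Lemma~\ref{lem:even}, $b_j$ thus commutes with every
$y(\gamma)$. In other words, $y(T_{v_j}\gamma)=y(\gamma)$ in $\Gamma$. Taking a
bridge that crosses $v_j$ exactly once gives $[v_j]\in K_C$. By
Lemma~\ref{lem:vanishing}, $K_C$ is the preimage of a normal subgroup
$K\subset\Pi$.

Finally, suppose $z\in K$, and work in a five-point disc containing a bridge.
Its braid group maps to $\Gamma'$ through the Burau image, and
$e(\alpha,\beta)^4$ dies by \eqref{eq:burau-y}. Conjugate by a half twist
between a point of $D_2$ and the fifth point. Then $e(\alpha,\beta')^4$ dies as
well, with $\langle\beta,\beta'\rangle=\pm1$. By \eqref{eq:comm}, so does
$\tau_\alpha^{32}$. Hence the half twist in $D_1$ has order dividing both $32$
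and $3$ in $\Gamma'$. So all half twists die, and with them $\SB$. By
\eqref{eq:bkappa} the $b_j$ die too, and $\Gamma'=1$.
\end{proof}

\section{The twisted Prym representation}

In this section we assume $z\neq1$ in $\Pi$. Put
\[
R:=\F_3[\Pi]/(z+1).
\]
Then $\Pi$ acts faithfully on $V=R$, with $z$ acting by $-1$. Let $\cV$ be the
corresponding local system on $N^\times$. For a section $s$ of $N_{C_t}$ with
reduced divisor $Z$, put
\[
H=H_1(C_t\setminus Z,\ s^*\cV).
\]
These spaces form a local system on the space of all $(t,s)$, which is a
$\C^\times$-bundle over $U$. The loop in the fiber acts by $-1$. We obtain a
homomorphism $\rho:\pi_1(U)\to\GL(H)/\{\pm1\}$.

\begin{lemma}\label{lem:rho}
The map $\rho$ factors through $\Gamma$. For $\Gamma'=\rho(\Gamma)$, the
subgroup $K$ of Proposition~\ref{prop:K} is trivial.
\end{lemma}

\begin{proof}
Let $\Delta\subset C$ be a disc with an odd number of points. The monodromy on
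$\partial\Delta$ is $-1$, so this circle has no twisted homology, and
\[
H=\bigl(V\otimes H_1(\widetilde\Delta,\F_3)\bigr)\oplus
H_1(C\setminus(\Delta\cup Z),s^*\cV).
\]
A braid in $\Delta$ acts, up to a global sign, by the Burau representation on
the first summand and trivially on the second. To see this, note that the
isotopy defined by the loop in $U_0$ and the isotopy supported in $\Delta$
differ by a loop of diffeomorphisms. Its tracks are central in $\pi_1(C)$,
hence trivial. So the two induced maps of local systems differ by a power of
$z$. It follows that $\rho$ kills $\sigma^3,T_4^3,T_3^2$ and $T_5^2$.

In the situation of Section~\ref{sec:local}, the monodromy on both boundary
circles of $W$ is $-1$, so $H$ splits in the same way. Outside $W$ the family
extends over all small $(t,a)$ and has no monodromy. The inner summand is $V$
tensored with the anti-invariant homology of the double cover $w^2=\xi-a$ of
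$W$. On this cover $b$ acts by twists about disjoint curves, so $b^3$ acts
trivially modulo $3$. For $a=0$ the cover is the Milnor fiber $\eta^2-w^4=t$,
whose homological monodromy has order four. So $\rho$ kills $b^3$ and $b'^4$.

For the last assertion, take a bridge $\gamma$ inside a five-point disc. The
splitting shows that
$(x,x')\mapsto\partial D_1\otimes x+\partial D_2\otimes x'$ embeds
$V\oplus V$ in $H$; this embedding does not depend on $\gamma$. The unique
unipotent lift $T$ of $\rho(T_\gamma)$ acts through $\tau_{\alpha+\beta}^2$.
Hence the image of $T-1$ is the graph in $V\oplus V$ of parallel transport
along $\gamma$. As $V$ is faithful, $\rho(y(\gamma))$ determines the class of
$\gamma$ over $S$.
\end{proof}

\begin{lemma}\label{lem:peripheral}
Every peripheral element of $\pi_1(U)$ has finite order under $\rho$.
\end{lemma}

\begin{proof}
Lift the punctured curve germ to the space of $(t,s)$. After a finite base
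change with parameter $\tau$, the pointed curves $(C_t,Z)$ extend to a nodal
family over a disc, with a morphism to $S$ and with disjoint marked sections in
the smooth locus. The section $s$ extends meromorphically, and its divisor is
the sum of the marked sections and a vertical divisor.

Cut a nearby fiber into annuli around the nodes and the complementary pieces.
Each complementary piece extends to a topologically trivial family over the
whole disc. There $s$ is a power of $\tau$ times a section vanishing only at
the marked points, so the monodromy on the twisted homology of the piece is
$\pm1$. Each annulus maps into a small ball of $S$. Its twisted homology
groups, and those of its boundary circles, are $V$ tensored with spaces of
dimension at most one over $\F_3$. So the monodromy on them is again $\pm1$. By
the Mayer--Vietoris sequence, the monodromy $m$ on $H$ satisfies
$(m^2-1)^2=0$. Hence $m^6=1$.
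\end{proof}

\section{Steinberg relations and proof of the main results}

\subsection{A map from the Steinberg group}
We keep the assumption $z\neq1$. The group $\St_3(R)$ has generators
$x_{ij}(r)$, for $r\in R$ and $i\neq j$ in $\{1,2,3\}$, which are additive in
$r$. For distinct $i,j,k$ they satisfy
\[
[x_{ij}(r),x_{ik}(r')]=[x_{ij}(r),x_{kj}(r')]=1,\qquad
[x_{ij}(r),x_{jk}(r')]=x_{ik}(rr').
\]

Choose disjoint discs $A_1,A_2,A_3\subset C$ with three points each, and base
points $a_i\in\partial A_i$. In $A_i$ choose two overlapping pairs $D_i,D_i^*$
based at $a_i$. Label them so that the lifts $\alpha_i,\alpha_i^*$ of their
boundaries through a common point above $a_i$ satisfy
$\langle\alpha_i,\alpha_i^*\rangle=-1$.

Fix paths in $N^\times$ from a base point to the $s(a_i)$, so that every path
in $C\setminus Z$ from $a_i$ to $a_j$ has a class in $\Pi$. For $u\in\Pi$, let
$y_{ij}(u)\in\Gamma$ be $y(\gamma)$, where $\gamma$ is a bridge of class $u$
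from $D_i$ to $D_j^*$. This is well defined by Proposition~\ref{prop:K}.

\begin{prop}\label{prop:St}
There is a homomorphism $\St_3(R)\to\Gamma$ with $x_{ij}(u)\mapsto y_{ij}(u)$
for all $u\in\Pi$.
\end{prop}

\begin{proof}
For fixed $i,j$, the $y_{ij}(u)$ commute by Lemma~\ref{lem:commute}, and their
cubes are trivial. By \eqref{eq:burau-y}, $y_{ij}(zu)=y_{ij}(u)^{-1}$. So
$y_{ij}$ extends additively to $R$, and it suffices to check the commutator
relations for $r=u$ and $r'=u'$ in $\Pi$.

Each relation involves two paths with one common end. We can represent their
classes by arcs outside the $A_l$ that meet only at this end. Indeed, pushing
the other two discs adjusts the classes in $\pi_1(C)$ independently, and
sliding an arc across a spare point multiplies its class by $z$. A neighborhood
of the two arcs and the $A_l$ is a disc with nine points. In its double cover,
choose points above the $a_l$ that are joined by lifts of the arcs. The three
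planes $\Z\alpha_l\oplus\Z\alpha_l^*$ are mutually orthogonal, and the Burau
image of $y_{ij}(u)$ is $e(\alpha_i,\alpha_j^*)^2$.

In the first two relations all vectors involved are orthogonal, so the Burau
images commute. In the third, the concatenated arc has class $uu'$, and
\eqref{eq:comm} gives
\[
[y_{ij}(u),y_{jk}(u')]=y_{ik}(uu')^{-2}=y_{ik}(uu').\qedhere
\]
\end{proof}

\begin{thm}\label{thm:pencil-proof}
The group $\Gamma$ defined in \eqref{eq:Gamma} has properties (i)--(iii) of
Theorem~\ref{thm:pencil}.
\end{thm}

\begin{proof}
Property (i) is Proposition~\ref{prop:K} for $\Gamma'=\Gamma$. If $\Gamma'$ is
finite, then $K$ has finite index in $\Pi$. Under the hypothesis of (ii) it
contains $z$, so $\Gamma'=1$.

Assume $z\neq1$. By Lemmas~\ref{lem:fill}, \ref{lem:rho} and
\ref{lem:peripheral}, $\rho$ factors through a projective quotient of $\Gamma$.
Let $A\subset\Pi$ satisfy $H_1(A,\Z)=H_2(A,\Z)=0$. It remains to find a
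homomorphism $A\to\Gamma$ whose composite with $\rho$ is injective.

For a unit $u\in R$ put
\[
w(u)=x_{12}(u)\,x_{21}(-u^{-1})\,x_{12}(u),\qquad h(u)=w(u)\,w(-1).
\]
The element $h(u)$ maps to $\diag(u,u^{-1},1)$ in $\GL_3(R)$. Let $T$ be the
subgroup of $\St_3(R)$ generated by the $h(u)$. By \cite[\S9]{Milnor}, an
element of $T$ with image $\diag(u_1,u_2,u_3)$ conjugates $x_{ij}(r)$ to
$x_{ij}(u_iru_j^{-1})$. In particular, the kernel of $T\to\GL_3(R)$ is central.

The element $h(u)h(u')h(u'u)^{-1}$ maps to $\diag([u,u'],1,1)$. Since $A$ is
perfect, $T$ contains a central extension of
$\{\diag(a,1,1):a\in A\}\simeq A$. This extension splits, by the vanishing of
$H_1$ and $H_2$. We get a homomorphism $d:A\to\Gamma$ with
\[
d(a)\,y_{12}(1)\,d(a)^{-1}=y_{12}(a).
\]
If $\rho(d(a))=1$, then $\rho(y_{12}(a))=\rho(y_{12}(1))$, and $a=1$ by
Lemma~\ref{lem:rho}.
\end{proof}

\subsection{Embeddings and Markov properties}
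Let $G_0$ be finitely presented. By Baumslag--Dyer--Miller \cite{BDM}, it embeds
in a finitely presented acyclic group $A$. Let $(E,J_E)$ be a group with a
central involution as in Theorem~\ref{thm:slofstra}(ii).

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Apply Theorem~\ref{thm:ball} to $A\times E$ and $J_E$. Then $A\subset\Pi$, and
$z$ is nontrivial but dies in every finite quotient of $\Pi$. By
Theorem~\ref{thm:pencil}, $\Gamma$ has a projective quotient that contains $A$
and has no nontrivial finite quotient. It is the fundamental group of a smooth
projective surface over $\Qbar$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take for $G_0$ a group that embeds in no projective group having $\mathcal P$.
Fix a smooth projective variety $X_+$ over $\Qbar$ such that $\pi_1(X_+)$ has
$\mathcal P$. If the trivial group has $\mathcal P$, let $X_+$ be a point.

Given a solution group $\Sigma$ with central generator $J_\Sigma$, put
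\[
G=A\times\bigl((E\times\Sigma)/\langle J_EJ_\Sigma\rangle\bigr),
\]
and let $J$ be the common image of $J_E$ and $J_\Sigma$. Then $J=1$ if and only
if $J_\Sigma=1$. Consider all collections consisting of:
\begin{itemize}
\item a smooth projective surface $S$ with a line bundle $N$ over $\Qbar$, and
a homomorphism $G\to\Pi(S,N)$ sending $J$ to $z$;
\item a smooth projective surface $X$ over $\Qbar$ and a surjection
$\Gamma\to\pi_1(X)$, where $\Gamma$ is computed from $(S,N)$.
\end{itemize}
These collections can be enumerated by an algorithm. Indeed, presentations of
all the groups are computable by triangulation, and homomorphisms and
surjections between finitely presented groups have finite certificates. For
each collection compute a smooth surface $Y$, cut out of $X_+\times X$ by ample
divisors, so that $\pi_1(Y)=\pi_1(X_+)\times\pi_1(X)$.

If $J_\Sigma=1$, then $z=1$ in every collection. By
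Theorem~\ref{thm:pencil}(i), every $X$ is simply connected, so every $\pi_1(Y)$
has $\mathcal P$. If $J_\Sigma\neq1$, then Theorems~\ref{thm:ball} and
\ref{thm:pencil}(iii) give a collection in which $\pi_1(X)$ contains $G_0$. For
this collection $\pi_1(Y)$ does not have $\mathcal P$.

An algorithm deciding $\mathcal P$ would therefore enumerate the solution
groups with $J_\Sigma\neq1$. Those with $J_\Sigma=1$ are enumerable as well,
and this contradicts Theorem~\ref{thm:slofstra}(iii).

In every collection $z$ is the image of $J_E$, so it dies in all finite
quotients of $\Pi(S,N)$. By Theorem~\ref{thm:pencil}(ii), every $X$ has trivial
\'etale fundamental group. When $X_+$ is a point we have $Y=X$, which proves
the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:list}]
Each listed property holds for the trivial group or for $\Z/2$, and both are
projective. Let $G_0$ be a finitely presented group that has unsolvable word
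problem and contains $\Z/2$ and a nonabelian free group. It embeds in no
finitely presented group with any of the listed properties, since finitely
presented hyperbolic, $\mathrm{CAT}(0)$, linear, residually finite and simple
groups have solvable word problem. So each property is Markov.
\end{proof}

\end{document}
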